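\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\lie}{\mathfrak}
\newcommand{\cF}{\mathcal F}
\newcommand{\cC}{\mathcal C}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\PSL}{\mathrm{PSL}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Mapping class group orbits of Hitchin and maximal representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Which algebraic subvarieties of a higher Teichm\"uller space are preserved by the mapping class group? In every genus $g\ge3$ we answer this for the Hitchin components of all split simple groups: they are the Hitchin components of subgroups. We also show that every Zariski dense maximal representation in $\Sp(4,\R)$ has a Zariski dense orbit.
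\end{abstract}

\maketitle

\section{Introduction}

A geometric property of a surface group representation should not depend on how the surface is marked. This paper asks which \emph{algebraic} conditions on a point of a higher Teichm\"uller space pass this test.

Let $\Sigma$ be a closed oriented surface of genus $g$, with fundamental group $\Gamma$ and mapping class group $\Mod(\Sigma)$. The obvious invariant condition on a representation of $\Gamma$ is that it factor through a given subgroup. Bradlow, Garc\'ia-Prada and Gothen \cite{BGG} studied this condition for maximal representations in $\Sp(4,\R)$. They found that only three subgroups $G_i$, $G_p$, $G_\Delta$ need be considered, and that $2g-3$ components, now called the \textbf{Gothen components}, avoid all three. This leaves open the possibility of distinguished algebraic loci of some other kind, both in these components and in the Hitchin components. Our question is therefore: \emph{if a representation in one of these components has Zariski dense image, is its mapping class group orbit Zariski dense?}

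The answer is yes, as soon as $g\ge3$.

\begin{theorem}\label{intro1}
Let $g\ge3$, let $\Lambda\subset\Mod(\Sigma)$ have finite index, and let $\rho$ be a Hitchin representation in a split simple adjoint group.

(1) If $\rho$ has Zariski dense image, then its $\Lambda$-orbit is Zariski dense in the Hitchin component.

(2) In general, the orbit has the same Zariski closure as the Hitchin component of $H$, where $H$ is the Zariski closure of the image of $\rho$.
\end{theorem}

For $\PSL(n,\R)$ the proper invariant subvarieties are thus the Fuchsian locus, the symplectic or orthogonal locus, and the $G_2$ locus when $n=7$.

\begin{theorem}\label{intro2}
Let $g\ge3$ and let $\Lambda\subset\Mod(\Sigma)$ have finite index.

(1) A maximal representation in $\Sp(4,\R)$ has Zariski dense $\Lambda$-orbit in the character variety if and only if it does not factor through a conjugate of $G_i$, $G_p$ or $G_\Delta$.

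(2) No proper $\Lambda$-invariant subvariety meets a Gothen component.
\end{theorem}

Two features of these results should be pointed out.
\begin{itemize}
\item They concern every orbit, and the genus does not have to grow with the rank.
\item They imply that the simple closed curves alone have Zariski dense image. More generally, the traces of simple curves in non-isomorphic Zariski dense Hitchin representations satisfy no polynomial relation (Corollary~\ref{cor:simple}).
\end{itemize}

The classification of invariant subvarieties of character varieties is one of the problems discussed in Litt's survey \cite{Litt}. By the ergodicity theorem of Pickrell and Xia \cite{PX}, very general orbits are Zariski dense. Individual orbits have been studied mainly in rank one, by Previte--Xia \cite{PrX}, Biswas--Gupta--Mj--Whang \cite{BGMW} and Golsefidy--Tamam \cite{GT}. In higher rank, Landesman and Litt \cite{LL} classified the finite orbits of representations of dimension less than $\sqrt{g+1}$. Without a bound on the dimension some hypothesis on the representation is needed, since there are representations with infinite image whose conjugacy class is fixed by $\Mod(\Sigma)$ \cite{BKMS}.

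Like Goldman and Xia \cite{GX}, we begin by replacing Dehn twists with twist flows. An orbit closure is invariant under twisting along a simple curve, but only by the torus which the holonomy of that curve generates. The main difficulty is to show that this torus is maximal. If it is not, we show that the Zariski closure of the attracting flags of certain simple loops is the flag variety of a proper subgroup, and that $\Gamma$ preserves it (Section~\ref{sec:I}). Maximal representations need further arguments because they are in general not Borel Anosov (Section~\ref{sec:III}).

It then remains to see that the twists span the tangent space (Section~\ref{sec:IV}). For Hitchin representations in $\PSL(n,\R)$ this last step is the infinitesimal form of the simple length rigidity theorem of Bridgeman, Canary and Labourie \cite{BCL}, which is the closest earlier work. We borrow from them the idea of reading off traces of spectral projectors from highly twisted simple curves.

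Theorem~\ref{intro1} is false for $g=2$ (Section~\ref{sec:g2}). We do not treat the other higher Teichm\"uller spaces, such as the non-Hitchin maximal components of $\Sp(2n,\R)$ for $n\ge3$. Until Section~\ref{sec:g2} we assume $g\ge3$.

\section{Basic background on representations and simple curves}

\subsection{Flags and loxodromic elements}

Let $G$ be a connected complex semisimple group with its split structure over $\mathbb Q$, and let $G_\R$ be its group of real points. Fix a split maximal torus $T$, opposite Borel subgroups $B=TN$ and $B^-=TN^-$, and the simple roots $\Delta$. Let $\lie a\subset\lie t$ be the real span of the coroots. Let $\cF$ be the variety of Borel subgroups, or \textbf{flags}. We write $hB$ and $hB^-$ for the translates of $B$ and $B^-$ by $h$, and call such a pair \textbf{transverse}. For $h\in N^-TN$, let $[h]$ be its component in $T$.

An element $s\in G_\R$ is \textbf{loxodromic} if its Jordan projection $\lambda(s)\in\lie a$ is regular. Then $s=h\tau h^{-1}$ with $h\in G_\R$, $\tau\in T_\R$ and $\tau^2=\exp2\lambda(s)$. We call $h$ a \textbf{frame} of $s$. The attracting and repelling flags of $s$ are $x(s)=hB$ and $y(s)=hB^-$.

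Suppose that $s_1,\dots,s_k$ are loxodromic with frames $h_i$, let $s\in G_\R$, and put $h_{k+1}=sh_1$. If each $h_iB^-$ is transverse to $h_{i+1}B$, then as all $n_i\to\infty$
\begin{equation}\label{eq:asymp}
\lambda(s_1^{n_1}\cdots s_k^{n_k}s)-\sum_i n_i\lambda(s_i)\longrightarrow\sum_i\log\bigl|[h_i^{-1}h_{i+1}]\bigr|.
\end{equation}
This standard formula (cf.\ \cite{Be}) holds because, in each irreducible representation, the normalized powers of $s_i$ converge to a projector of rank one.

\subsection{Hitchin and maximal representations}

We write $\gamma^\pm\in\partial\Gamma$ for the attracting and repelling points of $\gamma\neq1$. For $G$ adjoint, a \textbf{Hitchin representation} is a deformation in $G_\R$ of a Fuchsian representation composed with the principal embedding of $\PSL(2,\R)$ \cite{Hi}.

\begin{proposition}[\cite{La,FG,GW}]\label{prop:hitchin}
A Hitchin representation $\rho$ has a continuous equivariant map $\xi\colon\partial\Gamma\to\cF$ taking distinct points to transverse flags. For $\gamma\ne1$, the element $\rho(\gamma)$ is loxodromic with positive eigenvalues, and its attracting and repelling flags are $\xi(\gamma^\pm)$. If $h$ is a frame of $\rho(\gamma)$ and $z\ne\gamma^\pm$, then
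\[
\xi(z)=h\exp(v)B=h\exp(v')B^-,\qquad v\in\lie n^-,\ v'\in\lie n,
\]
where all simple root coordinates of $v$ and $v'$ are non-zero.
\end{proposition}

The last assertion is a consequence of the positivity of $\xi$.

A representation in $\Sp(4,\R)$ is \textbf{maximal} if its Toledo invariant is $2g-2$. We use the orthogonal representation $\C^5\subset\wedge^2\C^4$, in which the Lagrangian planes form the quadric $Q^3$ of null lines. Two Lagrangians are transverse if and only if their lines are not orthogonal.

\begin{proposition}[\cite{BILW}]\label{prop:maximal}
A maximal representation $\rho$ has a continuous equivariant map $\xi\colon\partial\Gamma\to Q^3(\R)$ taking distinct points to transverse Lagrangians. For $\gamma\ne1$, the element $\rho(\gamma)$ is proximal on $\C^5$, with attracting line $\xi(\gamma^+)$ and repelling hyperplane $\xi(\gamma^-)^\perp$. For distinct $z_1,z_2,z_3$, the plane $\xi(z_3)\subset\xi(z_1)\oplus\xi(z_2)$ is the graph of a definite symmetric matrix.
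\end{proposition}

The graph of a symmetric matrix $Q$ has coordinates $(1,Q,\det Q)$ in $\C^5$. Hence the images of three distinct points are linearly independent. Moreover, since a definite matrix has non-zero diagonal entries:
\begin{equation}\label{eq:definite}
\parbox{0.86\textwidth}{if a real split maximal torus has highest and lowest weight lines $\xi(z_1)$ and $\xi(z_2)$, then $\xi(z_3)$ has non-zero coordinates on all four non-zero weights of $\C^5$.}
\end{equation}

\subsection{Simple curves}

We call $\gamma\in\Gamma$ \textbf{simple} if it is freely homotopic to a \emph{non-separating} simple closed curve. Any two such curves are joined by a sequence in which consecutive curves cross exactly once \cite{FM}.

Let $b$ be a simple loop which crosses $k$ disjoint, pairwise non-isotopic simple closed curves once each. Let $c_i$ be the loop which follows $b$ to the $i$th crossing, goes round that curve in either direction, and returns. We call $(c_1,\dots,c_k;b)$, or any conjugate of it, a \textbf{chain}, and put $c_{k+1}=bc_1b^{-1}$. The elements $c_1^{n_1}\cdots c_k^{n_k}b$ are the images of $b$ under Dehn twists, so they are simple. The four points $c_i^\pm,c_{i+1}^\pm$ are distinct.

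A pair $(c,c')$ is \textbf{adjacent} if it belongs to a chain $(c,c';b)$ and the union of its two curves does not separate $\Sigma$. Any two disjoint curves with connected complement, joined by a simple arc in that complement, give an adjacent pair.

Since $g\ge3$, every non-separating curve $d$ belongs to a \textbf{bounding pair} $(d,d')$, which cuts $\Sigma$ into two \textbf{sides} $\Sigma_+$ and $\Sigma_-$ of positive genus. Take base points $o\in d$ and $o'\in d'$, and let $\Gamma=\pi_1(\Sigma,o)$. We extend representations to paths between $o$ and $o'$. Throughout, $\eta$ is a simple arc in $\Sigma_+$ from $o$ to $o'$, $\theta$ is a simple arc in $\Sigma_-$ from $o'$ to $o$, and
\[
t=\eta\theta,\qquad\delta=\eta d'\eta^{-1}.
\]
The group $\Gamma$ is generated by $\pi_1(\Sigma_+,o)$, $\pi_1(\Sigma_-,o)$ and $t$.

A \textbf{handle loop} of $\Sigma_\pm$ consists of a simple closed curve not separating $\Sigma_\pm$, tied to $o$ by a simple arc which meets it only at its end. Let $\cC_\pm\subset\Gamma$ be the set of handle loops. It is closed under inversion.

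\begin{lemma}\label{lem:curves}
(1) The set $\cC_\pm$ generates $\pi_1(\Sigma_\pm,o)$.

(2) One can choose an arc $\eta$ for each $c\in\cC_+$, and an arc $\theta$ for each $a\in\cC_-$, so that $(c,\delta,tat^{-1};t)$ is always a chain. The paths $c^n\eta$ and $\theta a^n$ are again homotopic to simple arcs.

(3) Each $c\in\cC_\pm$ has a \textbf{companion} $c'$: the pair $(c,c')$ is adjacent and $c^nc'c^{-n}\in\cC_\pm$ for all $n\in\Z$.
\end{lemma}

\begin{proof}
Let $c\in\cC_+$. Thickening $d$, the tying arc and one side of the curve of $c$ gives a pair of pants. Its complement in $\Sigma_+$ is connected, so its third boundary curve does not separate $\Sigma_+$. Thus $d$ is a product of two handle loops. Since $d$ and the standard handle loops generate, (1) follows.

Now continue the tying arc across the curve of $c$ into the complement of the pants. Continuing it to $o'$ gives $\eta$, and $\theta$ is found in the same way. Continuing it instead to the third boundary curve gives $c'$. The remaining assertions follow by twisting along $c$.
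\end{proof}

\section{Generic points of orbit closures}\label{sec:generic}

Let $\rho$ have Zariski dense image, and let it be either a Hitchin representation in a semisimple adjoint group or a maximal representation in $\Sp(4,\R)$. Let $\Lambda\subset\Mod(\Sigma)$ have finite index. We also write $\phi\in\Lambda$ for an automorphism of $\Gamma$ representing an element of $\Lambda$. Define
\[
Z=Z(\rho,\Lambda)\subset\Hom(\Gamma,G)
\]
to be the Zariski closure of the set of all $G$-conjugates of the $\rho\circ\phi$, for $\phi\in\Lambda$.

The singular locus of $Z$ is a proper invariant closed subset, so $\rho$ is a smooth point. After shrinking $\Lambda$ we may assume that $Z$ is irreducible and that $\Lambda$ is normal, of index $m$ say. Then $\Lambda$ contains the $m$th power of every Dehn twist.

The variety $Z$ is defined over a countable subfield $k\subset\R$. Let $U$ be a small connected neighbourhood of $\rho$ in $Z(\R)$. It is a real analytic manifold, Zariski dense in $Z$. Its points are Hitchin (respectively maximal) with Zariski dense image, since these conditions are open. By Baire's theorem there is a point $\sigma\in U$ such that:
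\begin{itemize}
\item[(G1)] $\sigma$ lies on no proper subvariety of $Z$ defined over $k$;
\item[(G2)] in the maximal case, for each finite subset of $\Gamma\smallsetminus\{1\}$, the dimension of the span of its attracting lines in $\C^5$ attains its maximum over $U$ at $\sigma$.
\end{itemize}
We call $\sigma$ a \textbf{generic point}. From now on $\xi$ is its boundary map, and $\lambda(\gamma)$, $x(\gamma)$, $y(\gamma)$ refer to $\sigma(\gamma)$. If $\phi\in\Lambda$ then $\sigma\circ\phi$ also satisfies (G1), and so
\begin{equation}\label{eq:galois}
\sigma\circ\phi\ \text{ is the image of $\sigma$ under a field automorphism of $\C$.}
\end{equation}

Let $S(\gamma)$ be the identity component of the Zariski closure of the group generated by the semisimple part of $\sigma(\gamma)$. It is a torus.

Let $(a;b)$ be a chain and let $z$ centralize $\sigma(a)$. The \textbf{twist} $\sigma_z$ of $\sigma$ along $a$ agrees with $\sigma$ on the complement of $a$ and sends $b$ to $z\sigma(b)$.

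\begin{lemma}\label{lem:twist}
If $z\in S(a)$ then $\sigma_z\in Z$.
\end{lemma}

\begin{proof}
The condition $\sigma_z\in Z$ is Zariski closed in $z$. It holds for all powers of $\sigma(a)^m$, because these twists come from Dehn twists in $\Lambda$.
\end{proof}

\section{Orbit closures of representations -- main results}

Let $\mathcal G$ denote $\cF$ in the Hitchin case and $Q^3$ in the maximal case. We regard elements of $\lie g$ as vector fields on $\mathcal G$.

\begin{definition}
The generic point $\sigma$ is \textbf{rich} if:
\begin{itemize}
\item[(R1)] $S(\gamma)$ is a maximal torus for every simple $\gamma$;
\item[(R2)] for every bounding pair, the sets $\{\xi(c^+):c\in\cC_\pm\}$ are Zariski dense in $\mathcal G$;
\item[(R3)] for every adjacent pair $(c,c')$, no non-zero element of $\lie g$ vanishes at all the points $\sigma(c)^n\xi(c'^+)$, $n\in\Z$.
\end{itemize}
\end{definition}

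When (R1) holds, $\sigma(\gamma)$ lies in $S(\gamma)$ and its powers are Zariski dense there.

\begin{theorem}\label{thm:main}
Let $g\ge3$ and let $\Lambda\subset\Mod(\Sigma)$ have finite index. Let $\rho$ be a Zariski dense representation which is either Hitchin in a split semisimple adjoint group, or maximal in $\Sp(4,\R)$. Then $Z(\rho,\Lambda)$ is the irreducible component of $\Hom(\Gamma,G)$ containing $\rho$.
\end{theorem}

\begin{proof}
Shrink $\Lambda$ as in Section~\ref{sec:generic}. The generic point is rich, by Theorem~\ref{thm:hitchinrich} in the Hitchin case and Theorem~\ref{thm:maxrich} in the maximal case. By Theorem~\ref{thm:tangent}, $Z$ is an irreducible component.

This component is preserved by all of $\Mod(\Sigma)$. Indeed, the Hitchin component is invariant, connected and contained in the smooth locus, while $\Hom(\Gamma,\Sp(4,\C))$ is irreducible \cite{Li}.
\end{proof}

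\begin{proof}[Proof of Theorems~\ref{intro1} and \ref{intro2}]
Part (1) of Theorem~\ref{intro1} is contained in Theorem~\ref{thm:main}. For (2), the group $H$ is connected because every $\rho(\gamma)$ has positive eigenvalues. By the theorem of Guichard and Sambarino \cite{Sa}, it is simple and contains a principal $\PSL_2$ (see the Appendix). The centralizer of this $\PSL_2$ is trivial, so $H$ is adjoint.

It suffices to check that $\rho$ is Hitchin in $H_\R$. Let $(E,\varphi)$ be its $H_\R$-Higgs bundle \cite{GGM}. By properness of the Hitchin function, $(E,s\varphi)$ has an accumulation point as $s\to0$. In Hitchin's parametrization for $G_\R$, the image of this point is the origin. Thus $\rho$ deforms inside $H_\R$ to a Fuchsian representation in a principal $\PSL(2,\R)$ of $G_\R$. This subgroup is also principal in $H_\R$, so Theorem~\ref{thm:main} applies to $H$.

By \cite{BGG}, a maximal representation which is not Zariski dense factors through a conjugate of $G_i$, $G_p$ or $G_\Delta$, and there is no such representation in a Gothen component. Representations which do factor lie in the proper invariant subvariety where the adjoint action is reducible. Hence Theorem~\ref{intro2} also follows from Theorem~\ref{thm:main}.
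\end{proof}

\begin{corollary}\label{cor:simple}
For $\rho$ as in Theorem~\ref{thm:main}, the set $\{\rho(\gamma):\gamma\text{ simple}\}$ is Zariski dense in $G$. This applies to $\rho=(\rho_1,\dots,\rho_k)$ whenever the $\rho_i$ are Zariski dense Hitchin representations in simple adjoint groups, no two of which differ by an isomorphism of the target groups.
\end{corollary}

\begin{proof}
The closure of this set is invariant under conjugation by $\rho(\Gamma)$, hence by $G$. It therefore contains $\rho'(a_1)$ for all $\rho'\in Z$, where $a_1,b_1,\dots,a_g,b_g$ are standard generators.

Evaluation at $a_1$ is dominant on $Z$. To see this, note that $Z$ contains a principal Fuchsian point. There the generators $a_2,\dots,b_g$ have finite centralizer, so the product of their commutators is a submersion \cite{Go84}, and the image of $a_1$ can be varied freely. The last assertion follows from Goursat's lemma.
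\end{proof}

\section{Analysis of simple curves I: relations among eigenvalues}\label{sec:I}

In this section $G$ is adjoint. The \textbf{rational hull} of a vector in $\lie a$ is the smallest rational subspace containing it. We consider a representation $\sigma\colon\Gamma\to G_\R$ satisfying three hypotheses.
\begin{itemize}
\item[(H1)] For all simple $\gamma$ the element $\sigma(\gamma)$ is loxodromic, and the rational hull of $\lambda(\gamma)$ is a subspace $\lie a_0$ independent of $\gamma$.
\item[(H2)] In every chain, $y(c_i)$ is transverse to $x(c_{i+1})$ for all $i$.
\end{itemize}
Let $T_0\subset T$ be the torus with Lie algebra $\lie t_0=\lie a_0\otimes\C$. Partition $\Delta$ into \textbf{classes} of roots having the same restriction to $\lie t_0$. Let $(c,c')$ be adjacent and let $h$ be a frame of $\sigma(c)$. By (H2), applied to the pair and to its inverses,
\begin{equation}\label{eq:coords}
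x(c')=h\exp(v)B,\qquad y(c')=h\exp(v')B^-,\qquad v\in\lie n^-,\ v'\in\lie n.
\end{equation}
\begin{itemize}
\item[(H3)] Each class contains a root $\alpha$ such that, for all adjacent pairs, the components of $v$ in $\lie g_{-\alpha}$ and of $v'$ in $\lie g_\alpha$ are non-zero.
\end{itemize}

Fix a bounding pair. Let $X$ and $Y$ be the Zariski closures in $\cF$ of $\{x(c):c\in\cC_+\}$ and $\{y(a):a\in\cC_-\}$.

\begin{theorem}\label{thm:torus}
If $\sigma$ is Zariski dense and satisfies (H1)--(H3), then $\lie a_0=\lie a$ and $X=Y=\cF$.
\end{theorem}

The proof occupies the rest of this section. Fix irreducible components $X_1\subset X$ and $Y_1\subset Y$.

\subsection{Cross ratios}

If $hB\in X_1$ and $hB^-\in Y_1$ are smooth points, translation by $h^{-1}$ identifies the tangent spaces there with subspaces $F_h\subset\lie n^-$ and $E_h\subset\lie n$.

\begin{lemma}\label{lem:bracket}
For $e\in E_h$ and $f\in F_h$, the component of $[e,f]$ in $\lie t$ lies in $\lie t_0$.
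\end{lemma}

\begin{proof}
Write $h_\gamma$ for a frame of $\sigma(\gamma)$. Apply \eqref{eq:asymp} to the chain of Lemma~\ref{lem:curves}(2). By (H1),
\[
\log\bigl|[h_a^{-1}h_c]\bigr|+\log\bigl|[h_c^{-1}\sigma(\eta)h_{d'}]\bigr|+\log\bigl|[h_{d'}^{-1}\sigma(\theta)h_a]\bigr|\in\lie a_0 .
\]
The second term depends only on $c$, and the third only on $a$.

Consider the cross ratio
\[
[l_1^{-1}h_1]\,[l_2^{-1}h_2]\,[l_1^{-1}h_2]^{-1}\,[l_2^{-1}h_1]^{-1}\in T,
\]
which is a rational function of the flags $h_iB$ and $l_jB^-$. If $\chi$ is a character of $T$ trivial on $T_0$, then $\chi^2$ of the cross ratio equals $1$ on a Zariski dense subset of $X^2\times Y^2$, hence wherever it is defined. Differentiate once in $h_2$ and once in $l_2$ at the point $h_i=l_j=h$. This gives $d\chi([e,f]_{\lie t})=0$.
\end{proof}

\subsection{Tangent directions}

Choose root vectors with $[e_\alpha,f_\alpha]=\alpha^\vee$. For a class $I$, let
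\[
h_I=\sum_{\alpha\in I}r_\alpha\alpha^\vee
\]
be the sum of the positive coroots of the root system generated by $I$. All $r_\alpha$ are positive. Up to scale, $h_I$ is the only vector in the span of these coroots on which the roots of $I$ agree.

The spaces $\bigoplus_{\alpha\in I}\lie g_{-\alpha}\subset\lie g/\lie b$ and $\bigoplus_{\alpha\in I}\lie g_{\alpha}\subset\lie g/\lie b^-$ define $G$-invariant distributions $D_I$ and $D'_I$ on $\cF$.

\begin{lemma}\label{lem:lines}
For every class $I$ we have $h_I\in\lie t_0$. On dense open subsets of $X_1$ and $Y_1$, the intersections $TX_1\cap D_I$ and $TY_1\cap D'_I$ are line fields, with non-zero components along every root of $I$.
\end{lemma}

\begin{proof}
Fix a regular dominant $\lambda_0\in\lie a_0$ and list the classes in non-decreasing order of their values on $\lambda_0$. Let $J$ be the union of the classes preceding $I$, and assume the lemma for them.

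\emph{Claim.} If a non-negative integral combination $\mu$ of simple roots agrees on $\lie t_0$ with the roots of $I$, then $\mu\in I$.

If $\mu$ involves a root outside $J$, evaluation at $\lambda_0$ shows that $\mu$ equals that root, which must then lie in $I$. Suppose instead that $\mu$ is supported on $J$. The $h_{I'}$ with $I'\subset J$ are linearly independent and lie in $\lie t_0$. Since the Cartan matrix of $J$ is invertible, the classes in $J$ restrict to a basis of linear forms on their span. So this span contains the vector $w$ on which all roots of $J$ equal $1$, namely half the sum of the positive coroots of $J$. Then $\mu(w)>0$, whereas $\alpha(w)\le0$ for $\alpha\in I$. This contradiction proves the claim.

The points $x(c)$, $c\in\cC_+$, which lie on $X_1$ and are smooth on $X$ are Zariski dense in $X_1$. Take such a $c$, with companion $c'$, and use the notation \eqref{eq:coords}. All the flags $\sigma(c)^nx(c')$ lie in $X$. By (H1), $X$ therefore contains $h\exp(\Ad(T_0)v)B$, and $0$ is in the closure of $\Ad(T_0)v$.

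The ideal of this orbit in $\lie n^-$ is graded by the characters of $T_0$. By the claim, its part of the same weight as the coordinates indexed by $I$ consists of linear forms in those coordinates. It follows that the component $v_I$ of $v$ in $\bigoplus_{\alpha\in I}\lie g_{-\alpha}$ is Zariski tangent at $0$ to the orbit closure. Hence $v_I$ is tangent to $X_1$ at $x(c)$.

Let $\alpha\in I$ be the root given by (H3). We have found, at a Zariski dense set of points, a vector of $TX_1\cap D_I$ with non-zero $\alpha$-component. Such a vector then exists on a dense open set. The same argument applies to $Y_1$.

At a generic transverse pair of points, write the two vectors as $f=\sum u_\beta f_\beta$ and $e=\sum u'_\beta e_\beta$. By Lemma~\ref{lem:bracket},
\[
0\ne\sum_{\beta\in I}u_\beta u'_\beta\,\beta^\vee\in\lie t_0 .
\]
This vector must be a multiple of $h_I$. So $h_I\in\lie t_0$, and all $u_\beta$ and $u'_\beta$ are non-zero. The same relation, with $e$ fixed, determines every vector of $TX_1\cap D_I$ up to scale, and symmetrically for $Y_1$.
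\end{proof}

Counting dimensions, and using that $G$ is adjoint, we obtain
\begin{equation}\label{eq:T0}
T_0=\{\tau\in T:\alpha(\tau)=\beta(\tau)\text{ whenever $\alpha$ and $\beta$ are in the same class}\},
\end{equation}
and the $h_I$ form a basis of $\lie t_0$.

\subsection{Homogeneity}

Put $f_I=\sum_{\alpha\in I}f_\alpha$ and $e_I=\sum_{\alpha\in I}r_\alpha e_\alpha$. Then $[e_I,f_I]=h_I$, and $[e_I,f_{I'}]=0$ for $I\neq I'$. These nilpotent elements generate the Lie algebra $\lie h$ of a connected algebraic group $H\supset T_0$.

By \eqref{eq:T0}, the vector $h_0\in\lie t$ on which all simple roots equal $2$ has the form $\sum m_Ih_I$. So $\lie h$ contains the principal $\lie{sl}_2$-triple $(\sum m_Ie_I,\,h_0,\,\sum f_I)$. In particular $H$ lies in no proper parabolic subgroup and is reductive.

\begin{lemma}\label{lem:homog}
There is $l\in G$ such that $X_1=Y_1=lH\cdot B$. Moreover, $\lie h\cap\lie t=\lie t_0$, and the simple root coordinates of any element of $\lie h\cap\lie n^-$ are constant on classes.
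\end{lemma}

\begin{proof}
Let $X^\circ$ and $Y^\circ$ be smooth dense open sets as in Lemma~\ref{lem:lines}, and set
\[
\mathcal P=\{l\in G: lB\in X^\circ,\ lB^-\in Y^\circ,\ f_I\in F_l\text{ for all }I\}.
\]
By \eqref{eq:T0} this is a principal $T_0$-bundle over the set of transverse pairs in $X^\circ\times Y^\circ$. Hence it is smooth and irreducible. By Lemma~\ref{lem:bracket}, the condition $f_I\in F_l$ is equivalent to $e_I\in E_l$.

Suppose that $l$ and $lb$ lie in $\mathcal P$, with $b\in B^-$. Then $b$ preserves the lines $\C e_I\subset\lie g/\lie b^-$, on which $N^-$ acts trivially. So $b\in T_0N^-$. The analogous statement holds for $B$. Therefore the left translate to $\lie g$ of the tangent space $T_l\mathcal P$ is
\[
\lie p_l=F_l\oplus\lie t_0\oplus E_l .
\]

The left invariant fields $e_I$ and $f_I$ are thus tangent to $\mathcal P$, and so is all of $\lie h$. For $s\in H$ near $1$ it follows that $ls\in\mathcal P$ and $\Ad(s^{-1})\lie p_l=\lie p_{ls}$. Consequently the $H$-submodule $\lie m$ generated by $\lie p_l$ satisfies
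\[
\lie h\subset\lie p_l\subset\lie m\subset\lie n^-\oplus\lie t_0\oplus\lie n .
\]
The principal $\lie{sl}_2$ acts on $\lie g$ with even weights and zero weight space $\lie t$. So $\lie m/\lie h$ has even weights and no zero weight, and therefore vanishes.

Hence $\lie p_l=\lie h$. This gives the last two assertions, and shows that $lH$ is the closure of $\mathcal P$. Since the centralizer of $h_0$ in $\lie h$ is $\lie t_0$, the groups $H\cap B$ and $H\cap B^-$ are opposite Borel subgroups of $H$. Thus $H\cdot B$ is closed. It contains $B^-$, which is the image of $B$ under the Weyl element of the principal $\lie{sl}_2$. So $X_1=lH\cdot B=lH\cdot B^-=Y_1$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:torus}}

The components $X_1$ and $Y_1$ were arbitrary, so $X=Y=lH\cdot B$. Call this variety $M$.

By the Bruhat decomposition of $H$, the group $lHl^{-1}$ is transitive on transverse pairs in $M$. Let $c\in\cC_\pm$, with companion $c'$. Both $x(c)$ and $y(c)=x(c^{-1})$ lie in $M$, so they equal $hB$ and $hB^-$ for some $h\in lH$. Then $\tau=h^{-1}\sigma(c)h\in T$.

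The flags $x(c')$ and $\sigma(c)x(c')$ lie in $M$ and are transverse to $y(c)$. They are therefore $h\exp(v)B$ and $h\exp(\Ad(\tau)v)B$, with both $v$ and $\Ad(\tau)v$ in $\lie h\cap\lie n^-$. The simple root coordinates of these vectors are constant on classes, and non-zero by (H3). By \eqref{eq:T0} we get $\tau\in T_0$, so $\sigma(c)M=M$.

Thus $M$ is invariant under $\pi_1(\Sigma_\pm,o)$. Let $M'$ be the variety constructed in the same way at $o'$. A handle loop of $\Sigma_+$ at $o'$, transported by $\eta$, is conjugate in $\pi_1(\Sigma_+,o)$ to a handle loop at $o$, and conversely. Hence $\sigma(\eta)M'=M$. Likewise $\sigma(\theta)M=M'$. So $M$ is also invariant under $t$, and therefore under $\Gamma$.

Zariski density now gives $M=\cF$. By Lemma~\ref{lem:lines} each $D_I$ has rank one. So every class is a single root, and $T_0=T$. \qed

\section{Analysis of simple curves II: Hitchin representations}

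\begin{theorem}\label{thm:hitchinrich}
In the Hitchin case the generic point $\sigma$ is rich.
\end{theorem}

\begin{proof}
Hypotheses (H2) and (H3) follow from Proposition~\ref{prop:hitchin}. We verify (H1).

For simple $\gamma$, let $\lie a_\gamma$ be the rational hull of $\lambda(\gamma)$. Its complexification is conjugate to the Lie algebra of $S(\gamma)$. By \eqref{eq:galois}, the subspaces $\lie a_{\phi(\gamma)}$, $\phi\in\Lambda$, are Weyl translates of $\lie a_\gamma$.

Let $(c_1,\dots,c_k;b)$ be a chain. When $m$ divides all the $n_i$, the vector $\lambda(c_1^{n_1}\cdots c_k^{n_k}b)$ thus lies in the union of the Weyl translates of $\lie a_b$. By \eqref{eq:asymp}, so does the convex cone spanned by the $\lambda(c_i)$. A convex cone covered by finitely many subspaces lies in one of them. So a single translate of $\lie a_b$ contains all the $\lie a_{c_i}$.

The case $k=1$, with symmetry and connectedness, shows that all $\lie a_\gamma$ have the same dimension. The case $k=2$ then gives $\lie a_c=\lie a_{c'}$ for adjacent pairs, with any orientations. Two curves crossing once are both adjacent to a third curve. Hence all $\lie a_\gamma$ coincide, which is (H1).

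Theorem~\ref{thm:torus} now gives (R1) and (R2). A vector field as in (R3) vanishes also at the limit points $x(c)$ and $y(c)$, so in a frame of $\sigma(c)$ it lies in $\lie t$. It annihilates the vector $v$ of \eqref{eq:coords}, all of whose simple root coordinates are non-zero. Hence it is zero.
\end{proof}

\section{Analysis of simple curves III: maximal representations}\label{sec:III}

Here $G=\Sp(4,\C)$ and $\sigma$ is a generic point in the maximal case. We write $\lambda=(\lambda_1,\lambda_2)$, with $\lambda_1\ge\lambda_2\ge0$, for the logarithms of the two largest moduli of eigenvalues on $\C^4$.

\subsection{The span of the handle loops}

For a non-cyclic subgroup $\Gamma'\subset\Gamma$, let $W(\Gamma')\subset\C^5$ be the span of the lines $\xi(\gamma^+)$, $\gamma\in\Gamma'\smallsetminus\{1\}$. We use the same notation for subsurfaces. This space is $\Gamma'$-invariant, of dimension at least $3$.

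Any $\Gamma'$-invariant subspace of dimension at least $3$ contains $W(\Gamma')$. Indeed, it is not contained in $W(\Gamma')^\perp$, so by proximality it contains one attracting line, and then by transversality all of them. Thus $\dim W(\Gamma')$ is the least dimension $\ge3$ of an invariant subspace, and \eqref{eq:galois} gives
\begin{equation}\label{eq:dimW}
\dim W(\phi(\Gamma'))=\dim W(\Gamma')\qquad(\phi\in\Lambda).
\end{equation}
We call a one-holed torus in $\Sigma$ \textbf{round} if its $W$ has dimension $3$.

Handle loops $c,b$ are \textbf{linked} if they generate the fundamental group of a one-holed torus in their side whose boundary loop at $o$ is $cbc^{-1}b^{-1}$. Every handle loop belongs, up to inversion, to a linked pair. The Dehn twists in the torus act by $c\mapsto cb^n$ and $b\mapsto bc^n$. In particular $cb$, $bc$ and $cbc^{-1}$ are handle loops.

For a bounding pair, let $E_\pm$ be the span of $\{\xi(c^+):c\in\cC_\pm\}$.

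\begin{lemma}\label{lem:span1}
We have $\dim E_+\ne3$. If there is no round torus, then $E_+=\C^5$.
\end{lemma}

\begin{proof}
Suppose that either $\dim E_+=3$, or $\dim E_+=4$ and there is no round torus.

\emph{Step 1: $E_+=W(\Sigma_+)=W(\Sigma_+\smallsetminus\eta)$ for every $\eta$.} Let $(c,b)$ be linked and let $c'$ be a companion of $c$. Let $F\subset E_+$ be spanned by
\[
\xi(c^\pm),\quad\xi(b^\pm),\quad\xi((bc)^\pm),\quad\sigma(c)^n\xi(c'^+)\ \ (n\in\Z).
\]
Then $\sigma(c)F\subset E_+$. So $c$ preserves $E_+$ if $F=E_+$.

Otherwise $\dim F=3$ and there is no round torus. In that case $F$ is spanned by $\xi(c^\pm)$ and any one $\sigma(c)^n\xi(c'^+)$, so it is $c$-invariant. It then contains $\xi((cb)^+)=\sigma(c)\xi((bc)^+)$. The element $b$ maps this line and $\xi(b^\pm)$ into $F$, so $F$ is also $b$-invariant. The torus of $(c,b)$ is then round, a contradiction.

Thus $E_+$ is invariant under $\pi_1(\Sigma_+)$, and equals $W(\Sigma_+)$. Since $\Sigma_+\smallsetminus\eta$ contains a one-holed torus, the subspace $W(\Sigma_+\smallsetminus\eta)$ has the same dimension.

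\emph{Step 2: $E_-\subset E_+$.} The group $\pi_1(\Sigma_+)$ is generated by $\pi_1(\Sigma_+\smallsetminus\eta)$ and $d$. The $m$th power $\phi$ of the Dehn twist along $t=\eta\theta$ fixes the former and multiplies $d$ by $t^{\pm m}$. By Step 1 and \eqref{eq:dimW}, $W(\phi(\pi_1(\Sigma_+)))=E_+$. So $t^m$ preserves $E_+$, and hence $\xi(t^-)\subset E_+$.

This holds for all $\theta$. For $a\in\cC_-$, take the arcs $\theta a^n$ of Lemma~\ref{lem:curves}(2). Since $(ta^n)^-\to a^-$ as $n\to\infty$, we get $\xi(a^-)\subset E_+$.

\emph{Step 3.} Step 1 now applies to $\Sigma_-$, and our assumption on dimensions forces $W(\Sigma_-)=E_-=E_+$. The argument of Step 2 applies equally at $o'$, so the spaces $W$ of the two sides agree there too. Hence $E_+$ is invariant under $\pi_1(\Sigma_\pm,o)$ and $t$. This contradicts Zariski density.
\end{proof}

\begin{proposition}\label{prop:span}
For every bounding pair, $E_+=E_-=\C^5$.
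\end{proposition}

\begin{proof}
By Lemma~\ref{lem:span1} it suffices to show that a round torus produces a side with $\dim E_+=3$. Let the torus be generated by curves $d$ and $t$ crossing once. Complete $d$ to a bounding pair for which $\Sigma_+$ has genus one and $t=\eta\theta$.

The mapping class group $\Mod(\Sigma_+)$, fixing the boundary pointwise, acts on $\Gamma$ and $\partial\Gamma$ and fixes $d$. Let $\Lambda_+$ be the preimage of $\Lambda$ in it. For $\phi\in\Lambda_+$ and $n\in m\Z$, the torus generated by $d$ and $\phi(\eta)d'^n\theta$ is round, by \eqref{eq:dimW}. As $n\to\infty$, the fixed points of the second generator tend to $\phi(\delta^+)$ and to $z=(\theta^{-1}d'\theta)^-$. Therefore the $3$-dimensional space $F$ spanned by $\xi(d^\pm)$ and $\xi(z)$ is $d$-invariant and contains every $\xi(\phi(\delta^+))$. So the set
\[
K=\{w\in\partial\Gamma:\xi(\phi(w))\subset F\text{ for all }\phi\in\Lambda_+\}
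\]
is closed, invariant under $d$ and $\Lambda_+$, and contains $\delta^+$.

Call $c\in\cC_+$ good if $c^\pm\in K$. If $c$ is tied along $\eta$ and crosses it once, then twisting along $c$ moves $\delta^+$ to $c^n\delta^+$, so $c$ is good. If $(c,b)$ is linked and $c$ is good, then $(cb^n)^-\in K$ for $n\in m\Z$. Letting $n\to\pm\infty$ shows that $b$ is good. Goodness is also preserved by inversion and by conjugation by $d$.

These three operations generate an equivalence relation on $\cC_+$ which is invariant under $\Mod(\Sigma_+)$. We claim that it has only one class. The group $\Mod(\Sigma_+)$ is transitive on $\cC_+$ up to inversion. It is generated by the boundary twists and the twists along curves $a_1,b,a_2$, where $a_1,a_2,d$ bound a pair of pants and $b$ crosses each $a_i$ once \cite{FM}. Take a handle loop $c$ in these pants which crosses $b$ once. The twists along $a_1,a_2,d'$ fix $c$, and the twist along $d$ conjugates it by $d$. The twist along $b$ sends it to $cb^{\pm1}$, which is linked with $b$, as is $c$. So every generator preserves the class of $c$, which proves the claim.

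Hence all handle loops are good, and $E_+=F$.
\end{proof}

\subsection{The tori of simple curves}

For simple $\gamma$, let $\kappa_\gamma(s)$ act by $s$ on the Lagrangian $\xi(\gamma^+)$ and by $s^{-1}$ on $\xi(\gamma^-)$. The torus $S(\gamma)$ contains the hyperbolic part of $\sigma(\gamma)$. If it has rank one, it is therefore the image of a real cocharacter with weights $\pm p,\pm q$ on $\C^4$, where $p\ge q>0$ and $\lambda(\gamma)\in\R(p,q)$. Define the \textbf{slope} of $\gamma$ to be $p/q$ in this case, and $1$ if $S(\gamma)$ has rank two. Whenever the slope is $1$, the torus $S(\gamma)$ contains $\kappa_\gamma$.

\begin{lemma}\label{lem:slope}
Every simple curve has slope $1$.
\end{lemma}

\begin{proof}
Suppose that $b$ has slope $p/q>1$. The eigenvalues of $\sigma(b)$ satisfy a relation $z_1^{qn}=z_2^{pn}$ with $n>0$. By (G1) this relation holds, for some labelling of the eigenvalues, throughout $Z$. So $\lambda(\sigma'(b))\in\R(p,q)$ for all real $\sigma'\in Z$.

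Let $(a;b)$ be a chain. Let $\kappa$ be the cocharacter of $S(a)$ described above, with weights $(p',q')$, taking $\kappa=\kappa_a$ if $a$ has slope $1$. By Lemma~\ref{lem:twist},
\begin{equation}\label{eq:slope}
\lambda(\kappa(s)\sigma(b))\in\R(p,q)\qquad(s>0).
\end{equation}
As $s\to\infty$ we have $\lambda_1\le p'\log s+O(1)$. Transversality of $\xi(ba^+)$ and $\xi(a^-)$ gives $\lambda_1+\lambda_2=(p'+q')\log s+O(1)$. Hence $p'/q'\ge p/q$. By symmetry and connectedness all simple curves have the same slope, and we may take $(p',q')=(p,q)$.

Now expand the top eigenvalue of $\kappa(s)\sigma(b)$ in weight bases of $\C^4$ and $\C^5$. On $\C^4$ the normalized eigenvalues of $\kappa(s)$ are $1$, $s^{-(p-q)}$, $s^{-(p+q)}$, $s^{-2p}$. Let $b_{ij}$ be the entries of $\sigma(b)$. Since $\lambda_1=p\log s+O(1)$, we have $b_{11}\ne0$, and
\[
\lambda_1=p\log s+\mathrm{const}+\psi(s^{-(p-q)})+O(s^{-(p+q)}).
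\]
Here $\psi$ is the analytic function, vanishing at $0$, determined by the upper left $2\times2$ block. It is identically zero if $b_{12}b_{21}=0$, and $\psi'(0)\ne0$ otherwise.

On $\C^5$ the normalized eigenvalues begin with $1$, $s^{-2q}$, $s^{-(p+q)}$. The corresponding entries $b'_{21}$ and $b'_{12}$ are coordinates of $\xi(ba^+)$ and $\xi(b^{-1}a^-)$, and are non-zero by \eqref{eq:definite}. So
\[
\lambda_1+\lambda_2=(p+q)\log s+\mathrm{const}+Cs^{-2q}+o(s^{-2q}),\qquad C\ne0 .
\]
Since $2q<p+q$, comparison with \eqref{eq:slope} forces $p-q=2q$.

Thus (H1) holds with $\lie a_0=\R(3,1)$, and the two simple roots form one class. By \eqref{eq:definite}, the long root satisfies (H3). For (H2), the Lagrangians in a chain are transverse, so $\lambda_1+\lambda_2$ is additive up to bounded error on $c_1^n\cdots c_k^nb$. The same is then true of $\lambda_1=\frac34(\lambda_1+\lambda_2)$. Hence the product of the attracting projectors of the $\sigma(c_i)$ on $\C^4$ with $\sigma(b)$ has non-zero trace. This is the remaining transversality condition.

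Theorem~\ref{thm:torus}, applied in the adjoint group, gives $\lie a_0=\lie a$, a contradiction.
\end{proof}

\begin{proposition}\label{prop:R1}
The representation $\sigma$ satisfies (R1).
\end{proposition}

\begin{proof}
Let $d$ be simple and complete it to a bounding pair. Consider the differential at $\sigma$ of the evaluation map $Z\to G$ at $d$, translated on the right to $\lie g$. Let $\zeta\in\lie g=\lie{so}(5,\C)$ be Killing orthogonal to its image.

By Lemmas~\ref{lem:twist} and \ref{lem:slope}, the image contains the generator of $\kappa_t$ for every $t=\eta\theta$. This generator spans $\xi(t^+)\wedge\xi(t^-)$, so $\zeta\,\xi(t^+)\perp\xi(t^-)$. Replace $t$ by $c^nta^n$ and let $n\to\infty$. We get $\zeta\,\xi(c^+)\perp\xi(a^-)$ for all $c\in\cC_+$ and $a\in\cC_-$. By Proposition~\ref{prop:span}, $\zeta=0$.

So evaluation at $d$ is dominant. By (G1), the eigenvalues $z_1,z_2$ of $\sigma(d)$ are multiplicatively independent.
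\end{proof}

\subsection{Summary}

\begin{theorem}\label{thm:maxrich}
In the maximal case the generic point $\sigma$ is rich.
\end{theorem}

\begin{proof}
For an adjacent pair, let $E(c,c')$ be the span of $S(c)\xi(c'^+)$. We first show that it is always $\C^5$. If not, choose a pair for which $E=E(c,c')$ has the least dimension.

The complement of the two curves and the arc joining them is connected, of genus $g-2\ge1$. So $c$ belongs to a bounding pair with a side $\Sigma_+$ of genus one, which is disjoint from $c'$ and meets the arc in an initial segment $\eta$. The group $\pi_1(\Sigma_+)$ is generated by $c$ and by handle loops $a$ which are tied along $\eta$ and cross it once. For each such $a$, the pair $(a,c')$ is adjacent.

Twist along $a$ by a real $z\in S(a)$ close to $1$. Then $\sigma_z\in U$, the image of $c$ is unchanged, and the attracting line of $c'$ becomes $z\xi(c'^+)$. By (G2), the $\sigma(c)$-invariant subspace generated by this line has dimension at most $\dim E$. Since $\sigma(c)$ has distinct eigenvalues, it has only finitely many invariant subspaces. By continuity the subspace in question is $E$.

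Such $z$ are Zariski dense in $S(a)$, so $E(a,c')\subset E$. By minimality equality holds, and $E$ is $a$-invariant. Thus $E$ is invariant under $\pi_1(\Sigma_+)$, and it has dimension at least $3$. This contradicts Proposition~\ref{prop:span}.

So the irreducible variety $S(c)\xi(c'^+)$ spans $\C^5$. An element of $\lie g$ vanishing on it acts on $\C^5$ as a scalar, and is therefore zero. This proves (R3).

For (R2), choose $c\in\cC_\pm$ such that $\xi(c^+)$ is a smooth point of the Zariski closure in question, and let $c'$ be a companion. The closure contains $S(c)\xi(c'^+)$. Use the chart of symmetric matrices with origin $\xi(c^+)$ and point at infinity $\xi(c^-)$. In it this orbit is a cone, since $S(c)$ contains $\kappa_c$, and it spans the chart. So the closure has a $3$-dimensional tangent space at $\xi(c^+)$, and equals $Q^3$.
\end{proof}

\section{Analysis of simple curves IV: the tangent space}\label{sec:IV}

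\begin{theorem}\label{thm:tangent}
If the generic point $\sigma$ is rich, then $Z$ is an irreducible component of $\Hom(\Gamma,G)$.
\end{theorem}

\begin{proof}
We use Goldman's results \cite{Go84,Go86}. The variety $\Hom(\Gamma,G)$ is smooth at $\sigma$, with tangent space $Z^1(\Gamma,\lie g)$. The space $H^1(\Gamma,\lie g)$ is symplectic. The infinitesimal twist along $\gamma$ in a direction $\zeta$ pairs with a cocycle $u$ to give, up to sign, the Killing product of $\zeta$ and $u(\gamma)$.

Since $T_\sigma Z$ contains the coboundaries, it suffices to show that a cocycle $u$ orthogonal to $T_\sigma Z$ is a coboundary. By (R1) and Lemma~\ref{lem:twist}, for each simple $\gamma$ the vector $u(\gamma)$ is orthogonal to the centralizer of $\sigma(\gamma)$. So it is tangent to the conjugacy class, and all traces of simple elements are stationary in the direction $u$. A dot will denote differentiation along a curve of representations tangent to $u$.

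Embed $\mathcal G$ in $\mathbb P(V)$ as the highest weight orbit of an irreducible representation $V$, taking $V=\C^5$ in the maximal case. Each $\gamma\ne1$ has a rank one attracting projector $\pi_\gamma=v_\gamma\otimes\varphi_\gamma$, which varies analytically with the representation.

Take the chain of Lemma~\ref{lem:curves}(2). Up to a relative error which is exponentially small together with its derivative, the trace of $c^n\delta^nta^n$ is the $n$th power of the product of the three top eigenvalues, multiplied by
\[
\tr(\pi_c\pi_\delta\sigma(t)\pi_a)=\varphi_a(v_c)\cdot\varphi_c(\sigma(\eta)v_{d'})\cdot\varphi_{d'}(\sigma(\theta)v_a)\ne0 .
\]
These traces are stationary for all $n$, so the displayed product is stationary. Its second factor depends only on $c$, and its third only on $a$. Absorbing them into $v_c$ and $\varphi_a$, we obtain
\[
\dot\varphi_a(v_c)+\varphi_a(\dot v_c)=0\qquad(c\in\cC_+,\ a\in\cC_-).
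\]

By (R2), the $v_c$ span $V$ and the $\varphi_a$ span $V^*$. Hence there is an endomorphism $L$ of $V$ with $\dot v_c=Lv_c$ and $\dot\varphi_a=-\varphi_aL$. The vector field of $L$ on $\mathbb P(V)$ is tangent to $\mathcal G$ at a Zariski dense set of points, and so everywhere. Every holomorphic vector field on $\cF$ or $Q^3$ comes from $\lie g$ \cite{De}. After changing $u$ by a coboundary, we may therefore assume that $\xi(c^+)$ is stationary for all $c\in\cC_+\cup\cC_-$.

If $c'$ is a companion of $c$, all the points $\sigma(c)^n\xi(c'^+)$ are then stationary. So $u(c)$ vanishes at these points, and $u(c)=0$ by (R3). Thus $u$ vanishes on $\pi_1(\Sigma_\pm,o)$.

By (R2), neither of these groups fixes a non-zero vector of $\lie g$, since such a vector would vanish at all the attracting points. The same argument at $o'$ shows that $u$ restricts to a coboundary on the group generated by $\pi_1(\Sigma_+,o)$ and $t\pi_1(\Sigma_-,o)t^{-1}$. This coboundary vanishes on $\pi_1(\Sigma_+,o)$, so it is zero. Finally, for $a\in\pi_1(\Sigma_-,o)$,
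\[
0=u(tat^{-1})=u(t)-\Ad\sigma(tat^{-1})\,u(t).
\]
Hence $u(t)=0$, and $u=0$.
\end{proof}

\section{The case $g=2$}\label{sec:g2}

A surface of genus $2$ has no bounding pairs, and the conclusion itself fails.

\begin{proposition}
For $g=2$ there are Zariski dense Hitchin representations in $\PSL(3,\R)$ whose orbits are not Zariski dense in the Hitchin component.
\end{proposition}

\begin{proof}
The hyperelliptic involution is central in $\Mod(\Sigma)$, so its fixed locus in the character variety is an invariant subvariety. Fix a complex structure $y^2=f(x)$, with canonical bundle $K$. Hitchin's parametrization by $H^0(K^2)\oplus H^0(K^3)$ is equivariant for the involution. In the $5$-dimensional space $H^0(K^3)$, the involution fixes exactly the line spanned by $dx^3/y^2$. So the fixed locus is proper and contains non-Fuchsian Hitchin representations. These are Zariski dense by \cite{Sa}.
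\end{proof}

\appendix

\section{Table}

The table lists the proper subgroups $H$ which occur as Zariski closures of Hitchin representations \cite{Sa}, apart from the principal $\PSL_2$. By Theorem~\ref{intro1}, their Hitchin components and the Fuchsian locus give all the proper irreducible invariant subvarieties when $g\ge3$.

\begin{center}
\begin{tabular}{|c||c|c|c|c|c|c|c|}
\hline
$G$ & $A_{2n-1}$ & $A_{2n}$, $n\ne3$ & $A_6$ & $B_3$ & $D_n$, $n\ge5$ & $D_4$ & $E_6$\\
\hline
$H$ & $C_n$ & $B_n$ & $B_3$, $G_2$ & $G_2$ & $B_{n-1}$ & $B_3$ (three classes), $G_2$ & $F_4$\\
\hline
\end{tabular}
\end{center}

\end{document}
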